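\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{theorem}{subsection}
\numberwithin{equation}{section}

\newcommand{\BB}{\mathbb B}
\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CA}{\mathcal A}
\newcommand{\CO}{\mathcal O}
\newcommand{\Abar}{\overline{\mathcal A}}
\newcommand{\Nbar}{\overline N}
\newcommand{\an}{{\rm an}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\qlog}{qlog}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Borel extension for compactified Siegel varieties]{A $p$-adic second main theorem and Borel extension for compactified Siegel varieties}
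\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a second main theorem over $\BC_p$ for analytic maps from the punctured disk to toroidal compactifications of Siegel modular varieties. It bounds the Nevanlinna height of a family of $g$-dimensional abelian varieties by $g^2/2$ times the counting function of its degenerate fibers, taken without multiplicities. It follows that, at suitable large level, the Baily--Borel compactification of any Shimura variety of Hodge type itself has the Borel extension property and is Brody hyperbolic over $\BC_p$. This is a $p$-adic analogue of a theorem of Nadel. It holds for every prime $p$ and for maps of arbitrary growth. The main step is a $p$-adic theorem of the fixed part for horizontal holomorphic one-forms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{The general set-up}
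Borel \cite{Bo} proved that a holomorphic map from a punctured disk to a Shimura variety of torsion-free level has no essential singularity. Like Picard's theorem, this concerns maps which omit the boundary, and over $\BC$ it has a stronger quantitative form. A map with an essential singularity must meet the boundary as often as its growth allows, up to a constant factor, even if multiplicities are ignored. For algebraic families of abelian varieties the corresponding statement is the Arakelov inequality of Faltings and Deligne \cite{Fa,De}; for the transcendental case see Brotbek--Brunebarbe \cite{BB}. Such inequalities explain the theorem of Nadel \cite{Na} and Noguchi \cite{No} that, at large level, entire curves in a compactified Shimura variety lie in its boundary.

Oswal--Shankar--Zhu--Patel \cite{OSZP} proved a $p$-adic Borel theorem for Shimura varieties of abelian type. Oswal--Pappas \cite{OP} treated all local Shimura varieties, and Bakker--Oswal--Shankar--Yao \cite{BOSY} treated all Shimura varieties at large primes. These results concern maps which avoid the boundary and are defined over a discretely valued field. The problem of working over $\BC_p$ is raised in \cite{JV} and \cite[\S 4]{OP}. The results available over $\BC_p$ include those of Cherry \cite{Ch} for curves, and those of Cherry--Ru \cite{CR}, which use differential forms on the target.

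In this paper we prove the quantitative theorem over $\BC_p$ for families of abelian varieties, and we deduce the analogue of Nadel's theorem. Our maps may cross the boundary infinitely often.

\subsection{Main results}
Let $p$ be any prime, $C=\BC_p$ and $k=\overline\BF_p$. Fix $n\geq 3$ prime to $p$. Let $\Abar$ be a smooth projective toroidal compactification over $W(k)$ of the moduli scheme $\CA_{g,n}$ of principally polarized abelian varieties with full level $n$ structure. We assume that its boundary $D$ has strict normal crossings. Let $G$ be the universal semi-abelian scheme, $\omega=(\Lie G)^\vee$ and $\lambda=\det\omega$. The integral model defines norms on these bundles.

Let $\BB^\times=\{0<|t|\leq1\}$ over $C$, and let $\eta_r$ be the Gauss point of the circle $|t|=1/r$. For a divisor $\sum m_a[a]$ on $\BB^\times$, put
\[
N\Big(\sum m_a[a],r\Big)=\sum_{|a|\geq 1/r}m_a\log(r|a|).
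\]
Consider a morphism $f:\BB^\times\to\Abar_C^\an$ whose image is not contained in $D$. Let $\Delta$ be the reduced divisor $f^{-1}(D)$, and let $\sigma$ be a nonzero meromorphic section of $f^*\lambda$. Set
\[
T_f(r)=N(\dv\sigma,r)-\log\|\sigma\|(\eta_r),\qquad \Nbar_f(r)=N(\Delta,r).
\]
Changing $\sigma$ changes $T_f$ by $O(\log r)$. All estimates are for $r\to\infty$, and the implied constants may depend on $f$.

\begin{theorem}\label{SMT}
For every such $f$,
\[
T_f(r)\leq \frac{g^2}{2}\,\Nbar_f(r)+O(\log r).
\]
\end{theorem}

There is no hypothesis on the growth of $f$, and no exceptional set of radii. The case $\Delta=\emptyset$ is Borel extension for $\CA_{g,n}$ over $\BC_p$.

Let $\CA^*_{g,m}$ be the Satake compactification at level $m$ over $C$.

\begin{theorem}\label{Borel}
Suppose that $m>6g^2$ and that $m$ has a divisor $n\geq3$ prime to $p$. Let $X$ be a variety over $C$ with a finite morphism to $\CA^*_{g,m}$. Then every morphism $\BB^\times\to X^\an$ extends to the closed unit disk $\BB$.
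\end{theorem}

For instance, $X$ can be $\CA^*_{g,m}$, the closure of the locus of Jacobians in it, or the Baily--Borel compactification of any Shimura variety of Hodge type of sufficiently deep level.

\begin{theorem}\label{Brody}
For $X$ as in Theorem \ref{Borel}, every analytic morphism from a connected algebraic group over $C$ to $X^\an$ is constant.
\end{theorem}

So these projective varieties satisfy the non-archimedean Green--Griffiths--Lang conjecture of Javanpeykar--Vezzani \cite[Conj.~1.1]{JV}.

The proofs depend on the following statement.

\begin{theorem}\label{Fixed}
Let $f$ be as in Theorem \ref{SMT}, and let $W\subset f^*\omega$ be a subbundle which is stable under the Gauss--Manin connection. On $\{0<|t|<1\}-\Delta$, the bundle $W$ has a basis $s_1,\dots,s_h$ of horizontal sections. Moreover, $\|s_1\wedge\dots\wedge s_h\|(\eta_r)$ is bounded away from zero as $r\to\infty$.
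\end{theorem}

We do not treat exceptional Shimura varieties. For $g>1$ we also do not reach the constant $g/2$ of the classical Arakelov inequality.

\subsection{Discussion of the proofs}
Differentiating sections of $f^*\omega$ repeatedly gives a filtration, as in the classical Pl\"ucker formulas. Its graded pieces are controlled by $\Nbar_f$, except for the last one, which is the largest horizontal subbundle $W$. The Kodaira--Spencer map says nothing about $W$. Over $\BC$ this causes no trouble, since a horizontal form $s$ has constant Hodge norm. There is no formula of this kind for the $p$-adic norm, and Theorem \ref{Fixed} takes its place.

To bound $\|s\|$ from below, we look for a bounded invariant vector field on which $s$ takes a nonzero constant value. We reduce $f$ modulo the maximal ideal, which gives a semi-abelian scheme over an infinite tree of projective lines. If $s$ is nonzero on a toric part, the positivity of the monodromy pairing produces a cocharacter over the whole tree, and its derivative is the vector field.

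Otherwise, de Jong's isogeny theorem \cite{dJ2} shows that $s$ comes from a constant abelian variety on each line. The smallest such varieties match at the nodes, up to isogeny. We have no control over the degrees of these isogenies, but the universal cover of a formal group does not see them. We therefore obtain global sections $P$ of the formal group of the family, with $s(\log P)$ constant.

It remains to bound $\log P$. Tate's pairing \cite{Ta} between the formal group and the dual Tate module takes values in the open unit disk around $1$. It thus attaches to $P$ a subharmonic function which is automatically bounded above. The maximum principle on the punctured disk then bounds $\log P$.

The idea of showing that a reduction is constant up to isogeny comes from \cite{OSZP}. Our approximation of Tate's pairing by analytic functions is in the spirit of Coleman \cite{Co}. We never use a Galois action on the field of definition of $f$, and this is why the argument works over $\BC_p$.

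\subsection{Organization}
Section \ref{s:pre} recalls the structure of degenerating abelian varieties and proves the local results. The four theorems are proved in \S\ref{s:proofs}, and \S\ref{s:questions} lists some open problems.

\section{Definitions and preliminaries}\label{s:pre}

\subsection{General assumptions and notation}\label{ss:notation}
Analytic spaces are Berkovich spaces over $C$, and $\val$ is the valuation of $C$, with values in $\BQ$. We fix $f$ as in Theorem \ref{SMT} and omit $f^*$ from the notation. Put $Y=\{0<|t|<1\}$. For $V\subset Y$, write $V^\circ=V-\Delta$.

Let $A$ be the abelian scheme over $Y^\circ$. Let $(H,\nabla)$ be its first de Rham homology, with the canonical logarithmic extension across $\Delta$. The residues of $\nabla$ are nilpotent. The polarization gives a horizontal symplectic pairing and an exact sequence
\[
0\to\omega\to H\to\Lie A\to0,
\]
with $\langle s,h\rangle=s(h\bmod\omega)$ for $s\in\omega$. We give $H$ a norm coming from a formal model over $\Abar_C^\an$. By compactness, other choices differ from it by a bounded factor.

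\subsubsection{}
Let $E$ be a subquotient of a tensor construction on $H$, with the induced norm. Define $T(E)$ like $T_f$, with $\det E$ in place of $\lambda$. By Jensen's formula, it is well defined up to an affine function of $\log r$. Shrinking the disk changes it by $O(\log r)$. We write $\preceq$ for an inequality up to $O(\log r)$.

The function $T$ is additive in exact sequences. If $E\to E'$ is generically an isomorphism and is uniformly bounded at the points $\eta_r$, then $T(E)\preceq T(E')$. We norm $\Omega=\Omega^1(\log\Delta)$ at $\eta_r$ by $\|dt/t\|=1$, so that $T(\Omega)=\Nbar_f$.

\subsubsection{}\label{sss:sub}
We need only piecewise affine potential theory on curves, see \cite{BR}. Our functions are continuous and, locally, are piecewise affine on a finite graph and locally constant off it. Such a function is \emph{subharmonic} if its outgoing slopes have nonnegative sum at each point. This property is stable under finite maxima and can be checked on a finite cover.

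Suppose that $\psi$ is subharmonic on $V^\circ$, for an open annulus $V\subset Y$ centered at $0$, and is bounded above near each point of $\Delta$. By the maximum principle, its slope into any open disk attached to the skeleton of $V$ is $\leq0$. Hence $\psi(\eta_r)$ is a convex function of $\log r$.

\begin{lemma}\label{approx}
Let a smooth curve without boundary have a locally finite covering by strictly affinoid domains $V_i$. Let $\epsilon>0$, and let $h_i\in\CO(V_i)$ satisfy $|h_i-h_j|\leq\epsilon$ on $V_i\cap V_j$. Then the functions $\log\max(|h_i|,\epsilon)$ glue to a subharmonic function.
\end{lemma}

\begin{proof}
They glue by the ultrametric inequality. A point where the value is $\log\epsilon$ is a minimum, so all slopes there are nonnegative. Let $y$ be a point with $|h_i(y)|>\epsilon$. If $y$ is not of type $2$, then $V_i$ is a neighborhood of $y$, and $\log|h_i|$ is harmonic at $y$.

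If $y$ is of type $2$, divide all the $h_i$ defined at $y$ by one constant of absolute value $|h_i(y)|$. They then reduce to the same rational function on the complete residue curve at $y$. The slopes at $y$ are the negatives of the orders of this function, so their sum is zero.
\end{proof}

\subsection{Formal models and uniformization}\label{ss:unif}

\subsubsection{}
Choose a semistable formal model $\mathfrak Y$ of $\BB^\times$, locally of finite type, to which $f$ extends. We require that the points of $\Delta$ specialize to distinct smooth points. To construct it, choose such a model for each annulus $|p|^{j+1}\leq|t|\leq|p|^j$, and take the union of the vertex sets.

Let $\Gamma$ be the union of those components $Z$ of the special fiber whose Gauss points $\eta_Z$ lie in $Y$. It is a locally finite tree of projective lines over $k$, and it carries the semi-abelian scheme $G$. The tubes $]Z[$ of its components form an open covering of $Y$. For a closed point $x\in\Gamma$, the space $]x[^\circ$ is an open disk, an open annulus or a punctured disk.

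Write $0\to T_x\to G_x\to B_x\to0$ for the toric and abelian parts of $G_x$, and $\Lambda_x$ for the character group of $T_x$. Define $T_Z$, $B_Z$ and $\Lambda_Z$ similarly at the generic point of a component $Z$. By \cite[I.2.9]{FC}, the torus $T_Z$ extends to a closed subtorus of $G$ over $Z$. It is split, since $Z\simeq\BP^1$. So for $x\in Z$ we have a surjection $\Lambda_x\to\Lambda_Z$, and $\Lambda_Z^\vee$ is saturated in $\Lambda_x^\vee$.

\subsubsection{}
Let $U$ be a closed point of $\Gamma$, or a sufficiently small dense affine open subset of a component. Write $\Lambda$ for the corresponding character group. We use the following standard facts; see \cite[Ch.~III and IV.5.7]{FC}, \cite{BL} and \cite[Ch.~I]{CI}.

\smallskip
(R1) Over $]U[$ there is a Raynaud extension $0\to T\to\widetilde G\to B\to0$. Here $T$ is the split torus with character group $\Lambda$, the family $B$ has good reduction, and $\widetilde G$ has the same completion as $G$ along the fiber over $U$. Over $]U[^\circ$ we have $A^\an=\widetilde G/\iota(\Lambda)$ for a period homomorphism $\iota$.

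\smallskip
(R2) At a point $y$, the tropicalization of $\iota$ is a positive definite symmetric form $\tau_y$ on $\Lambda$. It is rational if $y$ is classical or of type $2$. We also regard it as a map $\Lambda\to\Lambda^\vee\otimes\mathbb R$.

If $]x[^\circ$ is a disk, then $\tau_y$ is constant on it. Otherwise, in an annular coordinate $z$,
\[
\tau_y=\tau^0+\val(z(y))\,\nu,\qquad \nu\in\Hom(\Lambda_x,\Lambda_x^\vee).
\]
If $x\in Z$ and $y$ tends to $\eta_Z$, then $\tau_y$ tends to the pullback of the form $\tau_{\eta_Z}$ on $\Lambda_Z$. Indeed, $\tau_y$ is the combination of the generators of a cone whose coefficients are the valuations of local equations of $D$.

\smallskip
(R3) There is a horizontal filtration $H_T\subset H_G\subset H$ over $]U[^\circ$, with
\[
H_T=\Lambda^\vee\otimes\CO,\qquad H_G/H_T=H_B,\qquad H/H_G=\Lambda\otimes\CO .
\]
The outer pieces have the trivial connection, and $H_B$ is the de Rham homology of $B$. The bundle $H_G$ is the image of the homology of $\widetilde G$, and $H_G=H_T^\perp$. The induced pairing on $H_B$ is that of the principal polarization of $B$. We have $\omega\cap H_T=0$, the map $\omega\to\Lambda\otimes\CO$ is restriction to $T$, and its kernel is the Hodge bundle of $B$.

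\subsection{Lifting homomorphisms from the special fiber}
For an abelian variety or a $p$-divisible group $S$ over $k$, let $\mathbb D(S)$ be its covariant Dieudonn\'e module tensored with $C$. For a classical point $y\in\,]x[^\circ$, the Berthelot--Ogus isomorphism \cite{BO} identifies $H_{B,y}$ with $\mathbb D(B_x)$, compatibly with the pairings.

Let $S$ be an abelian variety over $k$, with formal group $\widehat S$. Set
\[
\widetilde S=\varprojlim_{\times p}\widehat S(\CO_C/p).
\]
This is a $\BQ_p$-vector space. Choose a formal abelian scheme $\mathcal S$ over $W(k)$ which lifts $S$, and let $E$ be its universal vector extension. Then $\mathbb D(S)=\Lie E\otimes C$. For $Q=(Q_j)\in\widetilde S$, lift each $Q_j$ to a point $Q_j'\in E(\CO_C)$, and put
\[
Q^E=\lim_j p^jQ'_j,\qquad \qlog Q=\log Q^E .
\]
This quasi-logarithm takes values in $\mathbb D(\widehat S)$, and it is functorial for quasi-homomorphisms of formal groups \cite[\S3.2]{SW}.

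Its image spans $\mathbb D(\widehat S)$ over $C$. To see this, we may replace $\widehat S$ by a simple isogeny factor. The span is nonzero, because the logarithm of a lift is surjective. It is also stable under the endomorphism algebra, which acts absolutely irreducibly.

\begin{proposition}\label{lift}
Let $Z$ be a component or a closed point of $\Gamma$, and let $u:S\times Z\to G|_Z$ be a homomorphism.
\begin{itemize}
\item[i)] There is a horizontal map $u_*:\mathbb D(S)\otimes\CO\to H$ over $]Z[^\circ$. At a classical point $y\in\,]x[^\circ$ it lands in $H_G$, and it induces the map $\mathbb D(S)\to\mathbb D(B_x)$ given by $u_x$.
\item[ii)] Each $Q\in\widetilde S$ defines a section $P(u,Q)$ of the formal group of $G$ over $]Z[^\circ$, with
\[
\log P(u,Q)=u_*(\qlog Q)\bmod\omega .
\]
This section is biadditive, functorial in $S$, and compatible with restriction from $Z$ to a closed point.
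\item[iii)] Each $\chi\in\Lambda_Z^\vee$ defines a horizontal section of $H$ over $]Z[^\circ$. It agrees with $\chi\in H_T$ on the tubes in \textup{(R3)}, and its image $d\chi$ in $\Lie A$ has norm at most $1$.
\end{itemize}
\end{proposition}

\begin{proof}
We adapt the construction of Messing \cite[Ch.~IV]{Me}. Let $V\subset\,]Z[^\circ$ be an affinoid lying over an affine open of $\mathfrak Y$, and let $R$ be its ring of power-bounded functions. The reduced special fiber of $R$ maps to $Z$. So $u$ is defined over $R/\varpi$, for some pseudo-uniformizer $\varpi$. By Drinfeld's rigidity lemma \cite[Lem.~1.1.3]{Ka}, a multiple $p^au$ lifts to a homomorphism $\bar u:\mathcal S\to G$ over $R/p^2$.

\emph{We claim that $\bar u$ lifts uniquely to a homomorphism $\varphi:E\to G$ of $p$-adic formal schemes over $R$.} The logarithm identifies the kernel of reduction modulo $p^2$ with $p^2\Lie G$. So the local lifts of $\bar u$, as a morphism of schemes, form a torsor with class
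\[
c\in H^1(\mathcal S,\CO)\otimes p^2\Lie G=\Hom(\omega_{\mathcal S^\vee},p^2\Lie G).
\]
This torsor is the pushout of $E$ along $c$. Hence there is a lift $\varphi$ on $E$ which is equivariant for $\exp\circ c$ on $\omega_{\mathcal S^\vee}$, and we can arrange that $\varphi(0)=0$. The expression $\varphi(e+e')-\varphi(e)-\varphi(e')$ descends to a map $\mathcal S\times\mathcal S\to p^2\Lie G$, and so it vanishes.

Two lifts differ by a homomorphism from $E$ to a vector group. In characteristic zero, this is linear on $\omega_{\mathcal S^\vee}$, and it splits the corresponding pushout of $E$. By universality the linear map is zero. The homomorphism then factors through $\mathcal S$, and is zero. This proves the claim.

i) The series $\exp\circ c$ converges on an open polydisk of radius slightly larger than $1$. So $\varphi$ extends to a homomorphism $E'\times V\to A^\an$, where $E'$ is the pushout of the generic fiber of $E$ to that polydisk. By the Poincar\'e lemma, $E'\times V$ has the same relative de Rham cohomology as $\mathcal S_C\times V$. No nonzero invariant form on $E'$ is exact, by the argument used for uniqueness. Counting dimensions, we get $H^1_{\rm dR}(E')=\mathbb D(S)^\vee$.

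Define $u_*$ as $p^{-a}$ times the transpose of $\varphi^*$ on relative $H^1_{\rm dR}$. It is horizontal, by functoriality of the Gauss--Manin connection, and it lifts $p^{-a}\Lie\varphi$. By uniqueness, these maps glue as $V$ varies.

At a classical point $y$, the map $\varphi$ factors through $\widetilde G_y$, so $u_*$ lands in $H_G$. Again by uniqueness, the composite $E\to B_y$ is induced by Messing's map of universal extensions. This gives the last assertion of (i).

ii) Put $P(u,Q)=\lim_j p^jP_j$, where $P_j\in G(R)$ is any lift of $\bar u(Q_{j+a})\in G(R/p)$. This formula shows the stated compatibilities. It also gives $P(u,Q)=\varphi((p^{-a}Q)^E)$, and we take logarithms.

iii) Homomorphisms from a torus to a smooth commutative group lift uniquely through nilpotent thickenings. So $\chi$ lifts to a homomorphism from the $p$-adic completion of $\BG_m$ to $G$ over $R$. Its derivative is integral. Pulling back a de Rham class and taking the residue gives the required horizontal section.
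\end{proof}

\subsection{The Gauss--Manin connection on tubes}

\begin{lemma}\label{annulus}
Let $x\in\Gamma$ be a closed point such that $]x[^\circ$ is an annulus or a punctured disk. Then the connection $H/H_T$ is trivial on $]x[^\circ$. If $s$ is a horizontal section of $H$ there, then its image in $\Lambda_x\otimes C$ is killed by $\nu$.
\end{lemma}

\begin{proof}
Since $k=\overline\BF_p$, the extension $G_x$ splits up to isogeny. So Proposition \ref{lift} gives a horizontal basis of $H_G$.

The connection on the universal vector extension $E(A)$ \cite{MM} defines an additive logarithmic derivative $\partial$, from sections of $E(A)$ to $H\otimes\Omega^1$. On sections lying above the formal group it equals $\nabla\circ\log$. For a cocharacter $\chi$ and a unit $h$, we have $\partial(\chi(h))=\chi\,dh/h$.

Let $a\in\Lambda_x$. Since $]x[^\circ$ is quasi-Stein, we can lift $\iota(a)$ to a section $P_a$ of $\widetilde G\times_BE(B)$. The image of $P_a$ in $E(A)$ lies above the zero section of $A$. It is therefore a section $h_a$ of $\omega$, and it maps to $\pm a$ in $\Lambda_x\otimes\CO$; see \cite[Ch.~I]{CI}. Thus $\nabla h_a=\partial P_a$.

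By (R2), we can write $P_a=\nu(a)(z)+c+P'$, where $c\in T(C)$ is constant and $P'$ has zero tropicalization. The image of $P'$ in $\widetilde G$ has a reduction in $G_x$ at each point. This reduction is constant, because on a semistable model it is given by maps from $\BP^1$ to the semi-abelian variety $G_x$. It is also torsion. So some multiple $jP'$, with $j\geq1$, lies above the formal group, and
\[
\nabla\big(h_a-j^{-1}\log(jP')\big)=\nu(a)\,dz/z .
\]
Here $\log(jP')\in H_G$ and $\nu(a)\in H_T$, which proves the first assertion. The second follows because $dz/z$ is not exact.
\end{proof}

For a component $Z$, let $S_Z$ be the $k(Z)/k$-trace of $B_Z$. The pullback of the extension $G$ to $S_Z$ is classified by points of $S_Z^\vee(k(Z))=S_Z^\vee(k)$, and these are torsion. So a multiple of the trace map lifts to $G$. By \cite[I.2.7]{FC}, it extends to a homomorphism
\[
u_Z:S_Z\times Z\to G|_Z .
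\]
Its kernel is finite in every fiber, as one sees on prime-to-$p$ torsion. The same is then true of each map $S_Z\to B_x$.

\begin{lemma}\label{trace}
Let $U\subset Z$ be a sufficiently small dense affine open subset. Every horizontal section of $H_B$ over $]U[$ is the image of $(u_Z)_*d$ for some $d\in\mathbb D(S_Z)$.
\end{lemma}

\begin{proof}
By Proposition \ref{lift}, these images form a space of dimension $2\dim S_Z$. It suffices to bound the dimension of the space of horizontal sections by this number.

Choose a finite field $\BF_q$ over which $U$, the abelian scheme $B_U$ and a point $x\in U$ are defined. Let $\mathcal E$ be the Dieudonn\'e $F$-isocrystal of $B_U$, evaluated on a formal lift of $U$ over $W(\BF_q)$. By Drinfeld's lemma, $B$ modulo $p$ is isogenous to the base change of $B_U$. Hence $H_B\simeq\mathcal E\widehat\otimes C$ as connections. The Banach space $C$ has a topological basis over $W(\BF_q)[1/p]$, so $H_B^\nabla=\mathcal E^\nabla\otimes C$.

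Now $\mathcal E^\nabla$ defines a constant sub-$F$-isocrystal of $\mathcal E$. It embeds in the fiber $\mathcal E_x$, which is semisimple because $B_x$ is an abelian variety over a finite field. So this subobject is the image of a morphism from the constant $F$-isocrystal $\mathcal E_x$ to $\mathcal E$.

The Dieudonn\'e functor on $U$ is fully faithful \cite{dJ1}. Moreover, for abelian varieties $B',B''$ over a finitely generated field of characteristic $p$, de Jong \cite[Thm.~2.6]{dJ2} proved that
\[
\Hom(B',B'')\otimes\BZ_p=\Hom(B'[p^\infty],B''[p^\infty]).
\]
Our morphism is therefore a $\BQ_p$-linear combination of maps induced by homomorphisms from the constant variety $B_x$ to $B_Z$. Each of these factors through the trace.
\end{proof}

\subsection{Tate characters and subharmonic functions}

\begin{proposition}\label{Liouville}
\textup{i)} Every subbundle $M\subset\Lie G$ on $\BB^\times$ satisfies $T(M)\preceq0$.

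\textup{ii)} Let $P$ be a section of $A$ over $Y^\circ$ which lies in the formal group at every point. Then $\|\log P\|(\eta_r)$ is bounded as $r\to\infty$.
\end{proposition}

\begin{proof}
Let $y\in Y^\circ$, and work over the completed algebraic closure of its residue field. The formal group $\widehat G_y$ is a connected $p$-divisible group. Its generic fiber is an open unit polydisk in $A_y^\an$. For a point $P$ of this polydisk, write $|P|$ for the largest absolute value of its coordinates.

By Cartier duality, each $\gamma\in\Hom(T_pA_y,\BZ_p(1))$ defines a homomorphism
\[
e_\gamma:\widehat G_y\to\widehat\BG_m .
\]
Every homomorphism arises in this way, since $T_p\widehat G_y$ is saturated in $T_pA_y$. By a theorem of Fargues \cite{Far}, the integral Hodge--Tate map has cokernel killed by $p^2$. In other words, the forms $de_\gamma$ span a lattice between $p^2\omega$ and $\omega$. So, for $\xi\in\bigwedge^h\Lie A_y$, the norm
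\[
\|\xi\|'=\max_{\gamma_1,\dots,\gamma_h}\big|(de_{\gamma_1}\wedge\dots\wedge de_{\gamma_h})(\xi)\big|
\]
is equivalent to $\|\xi\|$, uniformly in $y$.

We next approximate $e_\gamma$ in families. Fix $j$, and pass to a finite \'etale cover of $Y^\circ$ which trivializes $A[p^j]$. The class of $\gamma$ modulo $p^j$ defines a $\mu_{p^j}$-torsor on $A$, the pushout of $[p^j]:A\to A$. It is trivial along the zero section. On $\widehat G_y$ it is the Kummer torsor of the unit $e_\gamma$, because $e_\gamma\circ[p^j]=e_\gamma^{p^j}$.

Let $V$ be an affinoid of the cover, over which the formal group has integral coordinates. Let $\BB_\rho^g$ be the closed polydisk of a radius $\rho<1$ in $|C^\times|$. Line bundles on a closed polydisk over a complete field are trivial. So, after passing to a finite affinoid covering of $V$, our torsor on $V\times\BB^g_\rho$ is the Kummer torsor of a unit $F_\gamma$ which equals $1$ on the zero section. On each fiber,
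\begin{equation}\label{kummer}
F_\gamma=e_\gamma\, v^{p^j},
\end{equation}
where $v$ is a unit on $\BB_\rho^g$ with $v(0)=1$. Such a unit satisfies $|v(P)-1|\leq|P|/\rho$. In particular, $\|dF_\gamma(0)-de_\gamma\|\leq|p^j|/\rho$.

i) Let $\xi$ generate $\det M$ on a closed annulus $1/R\leq|t|\leq1$. By \eqref{kummer}, the determinants in the definition of $\|\xi\|'$ are approximated by analytic functions, uniformly on compact subsets disjoint from $\Delta$. Lemma \ref{approx} shows that $\log\|\xi\|'$ is subharmonic on the open annulus, away from $\Delta$. It is bounded near $\Delta$. By \S\ref{sss:sub}, its value at $\eta_r$ is convex in $\log r$.

Now compute $T(M)$ with the norm $\|\ \|'$ and a fixed meromorphic section. For $1<r<R$, it differs from $-\log\|\xi\|'(\eta_r)$ by an affine function of $\log r$. As $R$ is arbitrary, $T(M)$ is concave in $\log r$. Hence $T(M)\preceq0$.

ii) Put
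\[
\psi(y)=\max_\gamma|e_\gamma(P(y))-1|\leq|P(y)|<1 ,
\]
and fix $0<\epsilon<1$. On a given compact subset of $Y^\circ$ we have $|P|\leq\rho'<\rho$ for suitable radii. By \eqref{kummer}, we then have $|F_\gamma(P)-e_\gamma(P)|\leq\epsilon$ for large $j$. By Lemma \ref{approx}, the function $\log\max(\psi,\epsilon)$ is subharmonic on $Y^\circ$.

This function is negative. So its value at $\eta_r$ is convex in $\log r$ and bounded above, and hence is nonincreasing. It follows that $\psi(\eta_r)\leq\delta$ for some $\delta<1$ and all $r\geq2$. At these points,
\[
|de_\gamma(\log P)|=|\log e_\gamma(P)|\leq\sup_{i\geq1}\delta^i/|i|
\]
for every $\gamma$. This bounds $\|\log P\|'$, and therefore $\|\log P\|$.
\end{proof}

\section{Statements and proofs}\label{s:proofs}

\subsection{$p$-adic Borel extension}
In this subsection and the next we assume Theorem \ref{SMT}.

\begin{corollary}\label{defect}
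If $f$ does not extend to a morphism $\BB\to\CA_{g,n}^{*,\an}$, then $T_f(r)\neq O(\log r)$, and
\[
\limsup_{r\to\infty}\ \Nbar_f(r)/T_f(r)\geq2/g^2 .
\]
\end{corollary}

\begin{proof}
Suppose that $T_f(r)=O(\log r)$. A modular form $F$ of weight $w$ has bounded norm. So, if $f^*F\neq0$,
\begin{equation}\label{FMT}
N(\dv f^*F,r)\preceq w\,T_f(r).
\end{equation}
Thus $f^*F$ has finitely many zeros. A meromorphic function on $\BB^\times$ with finitely many zeros and poles is meromorphic at $0$. Since modular forms embed $\CA^*_{g,n}$ in projective space, $f$ extends. This proves the first assertion. The second follows from Theorem \ref{SMT}, applied along a sequence with $T_f(r)/\log r\to\infty$.
\end{proof}

To exploit the level, we use the ampleness of $a\lambda-D$, for $a>12$, on the perfect cone compactification of $\CA_g$ \cite{SB}; see also \cite{We}. It has the following consequence. Given $a>12$ and a point of $\CA_g$, there is a modular form $F$ of level one, nonzero at that point, whose weight $w$ and order of vanishing $e$ at the boundary satisfy $w<ae$. Here order $e$ means that only positive definite half-integral forms $\beta$ of minimum at least $e$ occur in the Fourier expansion.

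\begin{lemma}\label{order}
Suppose that a principally polarized abelian variety over $C(\!(z)\!)$ has a full level $m$ structure, $m\geq 3$, and has bad reduction. Then the value of $F$ on it vanishes to order at least $em$ at $z=0$.
\end{lemma}

\begin{proof}
The monodromy pairing has the form $mb$, where $b$ is an integral positive definite form of some rank $h\geq1$. By the Fourier--Jacobi expansion, the order is at least the minimum of $m\,{\rm tr}(\beta b)$, over positive definite forms $\beta$ of rank $h$ and minimum at least $e$. Hermite's constant in rank $h$ is at most $h$. Therefore
\[
{\rm tr}(\beta b)\geq h(\det\beta\cdot\det b)^{1/h}\geq h(\det\beta)^{1/h}\geq e.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{Borel}]
A morphism from $\BB^\times$ extends as soon as its composite with a finite morphism does. Indeed, near the puncture its coordinates are then integral over bounded functions, and so are bounded. We may therefore take $X=\CA^*_{g,m}$.

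The generic stratum met by the image is a component of some $\CA_{g',m}$, with $g'\leq g$. The normalization of its closure is the corresponding component of $\CA^*_{g',m}$, and the map lifts to it. Since $m>6g'^2$, we may assume that $g'=g\geq1$. The composite map to $\CA^*_{g,n}$ then lifts to a map $f$ to the blow-up $\Abar_C$, because its source is a smooth curve.

Choose $a>12$ with $ag^2/2<m$, and choose $F$ as above with $f^*F\neq0$. Lemma \ref{order} and \eqref{FMT} give $em\,\Nbar_f\preceq w\,T_f$. By Theorem \ref{SMT},
\[
T_f\preceq\frac{g^2w}{2em}\,T_f .
\]
The coefficient is less than $1$, so $T_f\preceq0$. Also $0\preceq T_f$, by \eqref{FMT}. By Corollary \ref{defect}, the map to $\CA^*_{g,n}$ extends, and hence so does the original map.
\end{proof}

\subsection{$p$-adic Brody hyperbolicity}

\begin{proof}[Proof of Theorem \ref{Brody}]
By \cite[\S2]{JV}, it suffices to consider analytic maps from $\BG_m$ and algebraic maps from abelian varieties. We may again take $X=\CA^*_{g,m}$.

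For $\BG_m$ we use the argument of \cite[\S3.2]{OP}. By Theorem \ref{Borel}, the map extends to $\BP^1$. If it is not constant, it is finite. Composing it with a function on $\BB^\times$ which has an essential singularity then contradicts Theorem \ref{Borel}.

Now let $\phi:A'\to X$ be a map from an abelian variety. Passing to a stratum and translating, we may assume that $\phi(0)\in\CA_{g,m}$. Let $\Sigma\subset A'$ be a smooth curve through $0$ which is a complete intersection of ample divisors, and let $q$ be its genus. Let $d_j$ be the degree of $(\phi\circ[j])^*\lambda$ on $\Sigma$. The Arakelov inequality \cite{De} and Lemma \ref{order} give
\[
d_j\leq\frac g2\Big(2q-2+\frac am\,d_j\Big),
\]
with $a$ as above. So the $d_j$ are bounded. As $d_j=j^2d_1$, we get $d_1=0$, and $\phi$ is constant.
\end{proof}

\begin{corollary}
Let $m$ be as in Theorem \ref{Borel}. Let $\mathcal M$ be the field of meromorphic functions on $\BG_m^\an$ or on $\mathbb A^{1,\an}$ over $\BC_p$. Every principally polarized abelian variety of dimension $g$ over $\mathcal M$ with a full level $m$ structure is constant.
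\end{corollary}

\begin{proof}
A point of the projective variety $\CA^*_{g,m}$ with values in $\mathcal M$ defines an analytic map from the curve. This map is constant by Theorem \ref{Brody}.
\end{proof}

\subsection{The proof of the second main theorem}
We deduce Theorem \ref{SMT} from Theorem \ref{Fixed}.

\begin{proof}
Define saturated subbundles of $H$ on $\BB^\times$ by $F^{-1}=H$, $F^0=\omega$ and
\[
F^{j+1}=\{s\in F^j\ |\ \nabla s\in F^j\otimes\Omega\}\qquad(j\geq0).
\]
They decrease to a horizontal subbundle $W$. Let $E_j=F^j/F^{j+1}$, and let $r_j$ be its rank. The connection induces injective $\CO$-linear maps
\[
E_j\to E_{j-1}\otimes\Omega\qquad(j\geq0),
\]
where $E_{-1}=\Lie G$.

These maps are uniformly bounded at the points $\eta_r$. To see this, cover $\Abar^\an_C$ by finitely many affinoids, on each of which the connection matrix is a combination, with bounded coefficients, of forms $dq/q$ and $dx$ with $x$ bounded. It then suffices to note that $|t\,dh/dt|\leq|h|$ for every $h$ in the completed residue field of $\eta_r$.

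The Kodaira--Spencer map $\omega\to\omega^\vee\otimes\Omega$ is symmetric, with kernel $F^1$. So it induces a generic isomorphism $E_0\to E_0^\vee\otimes\Omega$, and
\begin{equation}\label{E0}
T(E_0)\preceq\frac{r_0}2\,\Nbar_f .
\end{equation}
If $r_0\leq1$, each nonzero $E_j$ is a line bundle which injects into $E_0\otimes\Omega^j$. In this case
\[
\sum_{j\geq 0}T(E_j)\preceq\sum_{j=0}^{g-1}\Big(j+\frac12\Big)\Nbar_f=\frac{g^2}2\,\Nbar_f .
\]

Suppose that $r_0\geq2$. The bundle $E_j$ injects into $\Lie G\otimes\Omega^{j+1}$. Applying Proposition \ref{Liouville}(i) to the saturation of its image, we get $T(E_j)\preceq(j+1)r_j\Nbar_f$. The ranks $r_j$ are nonincreasing, and $\sum_{j\geq1}r_j\leq l$, where $l=g-r_0\leq g-2$. Together with \eqref{E0}, this gives
\[
\sum_{j\geq 0}T(E_j)\preceq\Big(\frac{g-l}2+\frac{l(l+3)}2\Big)\Nbar_f\leq\frac{g^2}2\,\Nbar_f .
\]

It remains to treat $W$. The residues of $\nabla$ are nilpotent, so the connection on $\det W$ has no poles. Hence the horizontal section $s_1\wedge\dots\wedge s_h$ of Theorem \ref{Fixed} extends to a nowhere vanishing section of $\det W$ on $Y$. Its norm at $\eta_r$ is bounded below, so $T(W)\preceq0$. Adding these estimates proves the theorem.
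\end{proof}

\subsection{The proof of Theorem \ref{Fixed}}

\begin{proof}
{\bf A) The connection $W$ is trivial:} Let $x$ be a node of the special fiber of $\mathfrak Y$ which lies on $\Gamma$, or the specialization of a point of $\Delta\cap Y$. Since $\omega\cap H_T=0$, the connection $W$ embeds in $H/H_T$ over $]x[^\circ$. By Lemma \ref{annulus}, it is trivial there.

For a component $Z$, the space $]Z[^\circ$ is the complement in $\BP^1$ of finitely many closed disks and points. Its ends are the spaces $]x[^\circ$ just considered. Gluing in trivial connections on disks, we extend $W$ to a connection on $\BP^1$. By GAGA, this connection is trivial. As $\Gamma$ is a tree, $W$ is trivial on $Y^\circ$. Let $W^\nabla$ be its space of horizontal sections.

Call a section $\xi$ of $\Lie A$ over $Y^\circ$ a \emph{test field} if $\|\xi\|(\eta_r)$ is bounded as $r\to\infty$, and $s'(\xi)$ is constant for every $s'\in W^\nabla$. We will prove:
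\begin{equation}\label{claim}
\text{for each nonzero $s\in W^\nabla$ there is a test field $\xi$ with $s(\xi)\neq0$.}
\end{equation}
This implies the theorem. Indeed, the test fields then map onto the dual of $W^\nabla$. So, for a basis $(s_i)$, there are test fields $\xi_j$ with $s_i(\xi_j)=\delta_{ij}$. Hence
\[
1\leq\|s_1\wedge\dots\wedge s_h\|\cdot\prod_j\|\xi_j\| .
\]

Fix $s\neq0$. By (R3), its restriction to the torus over $]x[^\circ$ is a constant $t_x\in\Lambda_x\otimes C$. By Proposition \ref{lift}(iii), the image $t_Z$ of $t_x$ in $\Lambda_Z\otimes C$ does not depend on the point $x\in Z$.

\medskip
{\bf B) The toric case:} By Lemma \ref{annulus} and (R2), the element
\[
\chi_x=\tau_y(t_x)\in\Lambda_x^\vee\otimes C
\]
does not depend on the classical point $y\in\,]x[^\circ$. Let $x\in Z$. By (R2), the pullback of $\tau_{\eta_Z}$ differs from $\tau_y$ by a rational multiple of $\nu$, and equals $\tau_y$ if $]x[^\circ$ is a disk. Thus
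\[
\chi_x=\tau_{\eta_Z}(t_Z)\in\Lambda_Z^\vee\otimes C .
\]

Let $L_x\subset\Lambda_x^\vee$ be the smallest saturated sublattice with $\chi_x\in L_x\otimes C$. By the last formula, it is contained in $\Lambda^\vee_Z$, and it is the same sublattice of $\Lambda_Z^\vee$ for all $x\in Z$. As $\Gamma$ is a tree, the $L_x$ form a single lattice $L$ of cocharacters of $G$ over $\Gamma$. By Proposition \ref{lift}(iii), $d\chi$ is a test field for every $\chi\in L$.

Suppose that $t_x\neq0$ for some $x$. Let $M\subset\Lambda_x\otimes\BQ$ be the smallest subspace with $t_x\in M\otimes C$. Then $L\otimes\BQ=\tau_y(M)$. The form $\tau_y$ is positive definite on $M$, so it is nondegenerate on $M\otimes C$. Therefore $s(d\chi)=\langle t_x,\chi\rangle\neq0$ for some $\chi\in L$. This proves \eqref{claim} in this case.

\medskip
{\bf C) The abelian case:} Assume now that all $t_x$ vanish. At each classical point $y\in\,]x[^\circ$, the vector $s(y)$ then lies in $H_G$. Its image
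\[
\bar s(y)\in H_{B,y}=\mathbb D(B_x)
\]
lies in the Hodge filtration, and it is nonzero because $\omega\cap H_T=0$.

\medskip
{\bf C1) A constant abelian variety over the tree:} Let $Z$ be a component, and let $U\subset Z$ be as in Lemma \ref{trace}. Over $]U[$, the image of $s$ in $H_B$ comes from some $d_Z\in\mathbb D(S_Z)$. The difference $s-(u_Z)_*d_Z$ is a horizontal section of $H_T$. So
\[
s=(u_Z)_*d_Z+\kappa_Z,\qquad\kappa_Z\in\Lambda_Z^\vee\otimes C .
\]
By Proposition \ref{lift}, both sides are horizontal sections on the connected space $]Z[^\circ$, so the equality holds on all of it. Consequently
\begin{equation}\label{sbar}
\bar s(y)=\mathbb D(u_{Z,x})(d_Z)
\end{equation}
for all $x\in Z$ and all classical $y\in\,]x[^\circ$. Here $u_{Z,x}$ also denotes the induced map to $B_x$.

Let $S'_Z\subset S_Z$ be the smallest abelian subvariety with $d_Z\in\mathbb D(S'_Z)$. It exists because $\mathbb D$ is exact on the isogeny category. The map $S_Z\to B_x$ has finite kernel. So, by \eqref{sbar}, the image of $S'_Z$ in $B_x$ is the smallest abelian subvariety whose Dieudonn\'e space contains $\bar s(y)$. This description does not involve $Z$.

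At a node $x=Z_1\cap Z_2$ we therefore obtain a quasi-isogeny $S'_{Z_1}\to S'_{Z_2}$ which is compatible with the two maps to $B_x$. It is also compatible with the two maps to $G_x$, since an abelian variety has no nonzero homomorphism to a torus. Because $\Gamma$ is a tree, we get a single abelian variety $S$ over $k$, and elements
\[
v_Z\in\Hom(S\times Z,G|_Z)\otimes\BQ
\]
which agree at the nodes. For each $x$, they identify $S$, up to isogeny, with an abelian subvariety of $B_x$, and $\bar s(y)\in\mathbb D(S)$.

\medskip
{\bf C2) Constructing test fields:} Let $Q\in\widetilde S$. For each $Z$, choose an integer $j_Z\geq1$ such that $j_Zv_Z$ is a homomorphism. Since $\widetilde S$ is a $\BQ_p$-vector space, we can form the section
\[
P(j_Zv_Z,\ j_Z^{-1}Q)
\]
over $]Z[^\circ$. By Proposition \ref{lift}(ii), it does not depend on $j_Z$, and these sections agree over the nodes. They glue to a section $P_Q$ of the formal group over $Y^\circ$.

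Proposition \ref{Liouville}(ii) shows that $\|\log P_Q\|(\eta_r)$ is bounded. For $s'\in W^\nabla$ we have, on $]Z[^\circ$,
\[
s'(\log P_Q)=\langle s',(v_Z)_*\qlog Q\rangle .
\]
This is a pairing of horizontal sections, so it is constant. Thus $\log P_Q$ is a test field.

\medskip
{\bf C3) Nonvanishing:} Fix a classical point $y\in\,]x[^\circ$. By (R3),
\[
s(\log P_Q)=\langle\bar s(y),\qlog Q\rangle,
\]
where the pairing on $\mathbb D(S)$ comes from the polarization induced by that of $B_x$. In particular, this pairing is nondegenerate.

Suppose that $s(\log P_Q)=0$ for all $Q$. Then $\bar s(y)$ is orthogonal to $\mathbb D(\widehat S)$. The orthogonal complement of $\mathbb D(\widehat S)$ in $\mathbb D(S)$ is the Dieudonn\'e space of the multiplicative part of $S[p^\infty]$. So $\bar s(y)$ lies in the Dieudonn\'e space of the multiplicative part of $B_x[p^\infty]$.

This multiplicative part lifts to $B_y[p^\infty]$. Its Dieudonn\'e space equals its Lie algebra, and so injects into $\Lie B_y$. But $\bar s(y)$ lies in the Hodge filtration, which is the kernel of $H_{B,y}\to\Lie B_y$. Hence $\bar s(y)=0$, a contradiction. This proves \eqref{claim}, and with it the theorem.
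\end{proof}

\section{Further questions}\label{s:questions}

1) Can $g^2/2$ be replaced by $g/2$ in Theorem \ref{SMT}? By \eqref{E0}, it would be enough to show that the kernel $F^1$ of the Kodaira--Spencer map satisfies $T(F^1)\preceq0$. We have shown this for its largest horizontal subbundle.

\smallskip
2) Is there a second main theorem over $\BC_p$ for exceptional Shimura varieties, or for geometric period images? Our proof uses abelian varieties both in Lemma \ref{trace} and in the positivity of polarizations.

\smallskip
3) Do the theorems hold over every complete extension of $\BC_p$, and without a level structure prime to $p$? We used the residue field $\overline\BF_p$ in Lemmas \ref{annulus} and \ref{trace}, and the value group $\BQ$ in step B. The level structure gives a semi-abelian scheme on a formal model of the disk itself, which is why the special fiber is a tree of rational curves.

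\end{document}
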